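\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\nil}{\operatorname{nil}}
\newcommand{\bx}{\operatorname{box}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\GG}{\Gamma}
\newcommand{\LL}{\Lambda}

\title{Ruzsa's discrete Brunn-Minkowski conjecture in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Brunn-Minkowski inequality for finite subsets $A,B$ of an arbitrary group. If $k\ge2$ and it takes at least $n\ge n_0(k)$ cosets of any virtually nilpotent subgroup of Hirsch length less than $k$ to cover $B$, then $|AB|^{1/k}\ge|A|^{1/k}+(1-n^{-1/k})|B|^{1/k}$. When $|A|\ge|B|$ the error $n^{-1/k}$ improves to $O_k(1/n)$. The first error is asymptotically optimal and the second has the optimal order. We also obtain the Breuillard-Green-Tao structure theorem for sets of doubling $K$ with the optimal rank $\lfloor\log_2K\rfloor$.
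\end{abstract}

\section{Introduction}

Non-empty compact sets $A,B\sub\mb{R}^k$ satisfy the Brunn-Minkowski inequality $|A+B|^{1/k}\ge|A|^{1/k}+|B|^{1/k}$; see \cite{Ga} for an account of its many consequences. With cardinality in place of volume the inequality fails in $\mb{Z}^k$, and it fails badly even for full-dimensional sets \cite{GG}. Ruzsa \cite{Ru} conjectured that it holds with $(1-\epsilon)|B|^{1/k}$ in place of $|B|^{1/k}$ once $B$ cannot be covered by some number $n_{k,\epsilon}$ of parallel hyperplanes. The case $A=B$ goes back to Freiman (see \cite{Bi,HK}), and Green and Tao \cite{GT} treated dense subsets of boxes. The conjecture was proved by van Hintum, Keevash and Tiba in the following form.

\begin{thm}[\cite{HKT}]\label{hkt}
Given $k$ and $t>0$ there is $c_{k,t}$ such that $|A+B|^{1/k}\ge|A|^{1/k}+(1-c_{k,t}/n)|B|^{1/k}$ whenever $A,B\sub\mb{Z}^k$ are finite, $|A|\ge t|B|$, and no $n$ parallel hyperplanes cover $B$.
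\end{thm}

The continuous inequality does not need commutativity. Jing, Tran and Zhang \cite{JTZ} and Jing and Tran \cite{JT} have shown that it holds in every unimodular locally compact group, with $k$ the noncompact Lie dimension. A discrete group has dimension zero in this sense, so their theorem gives no information on finite sets. For finite sets in general groups there are sharp one-dimensional estimates, such as those of Kemperman \cite{Ke} and Olson \cite{Ol}, and higher-dimensional estimates that lose constant factors \cite{CS,BGT,BT}. There are also sharp isoperimetric asymptotics for a fixed generating set of a fixed group of polynomial growth \cite{Mu}.

We show that Ruzsa's conjecture holds in all groups, with constants independent of the group. Throughout, $k\ge1$ is an integer and $A,B$ are finite and non-empty. Call a group \emph{thin} if it is finitely generated and virtually nilpotent, with Hirsch length less than $k$. The \emph{thickness} $w(B)=w_k(B)$ of a subset $B$ of a group $G$ is the least $n$ such that $B$ is covered by $n$ right cosets $\GG y$ of one thin subgroup $\GG\le G$. It is unchanged by translating $B$ on either side. For $G=\mb{Z}^k$ it is the least number of parallel hyperplanes covering $B$.

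\begin{thm}\label{main}
For every $k$ there is $c_k$ such that the following holds for all $t\in(0,1]$. If $A,B$ are subsets of any group with $|A|\ge t|B|$ and $w(B)\ge n$, then
\[ |AB|^{1/k}\ge|A|^{1/k}+\big(1-c_k\,t^{1/k-1}n^{-1}\big)|B|^{1/k}. \]
\end{thm}

With no assumption on $|A|$ we obtain an inequality whose error term is explicit.

\begin{thm}\label{exact}
For every $k\ge2$ there is $n_0(k)$ such that if $A,B$ are subsets of any group and $w(B)\ge n\ge n_0(k)$, then
\[ |AB|^{1/k}\ge|A|^{1/k}+\big(1-n^{-1/k}\big)|B|^{1/k}. \]
\end{thm}

Both results are sharp already in $\mb{Z}^k$. The cube $A=B=\{1,\dots,n\}^k$ shows that the order $1/n$ in Theorem \ref{main} is best possible. If $A$ is a point and $B$ consists of $N\ge k$ generic points, then $w(B)=N-k+1$ and $|A+B|^{1/k}=|A|^{1/k}+(1-N^{-1/k})|B|^{1/k}$. So the best constant $c_{k,t}$ in Theorem \ref{hkt}, which is asked for in \cite{HKT}, has order $t^{1/k-1}$ for fixed $k$ and $t\le1$. Moreover, for $k\ge2$ and small $\epsilon$, the least admissible value of Ruzsa's parameter satisfies
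\[ \lceil\epsilon^{-k}\rceil-k\le n_{k,\epsilon}\le\lceil\epsilon^{-k}\rceil-1, \]
whether one works in $\mb{Z}^k$ or in all groups at once.

The choice of thin subgroups is also forced. In the discrete Heisenberg group, the box with sides $N,N,N^3$ has doubling at most $8+o(1)$, yet it takes at least $N$ cosets of an abelian subgroup to cover it. Taking $k=4$, we see that `nilpotent' cannot be replaced by `abelian', nor Hirsch length by degree of growth.

Applied to balls, Theorem \ref{main} gives a Euclidean isoperimetric inequality that is uniform over Cayley graphs.

\begin{cor}\label{cayley}
Let $S$ be a finite symmetric generating set, containing the identity, of a group that is not thin. If $m\ge c_k$ and $|A|\ge|S^m|$ then $|AS^m|^{1/k}\ge|A|^{1/k}+(1-c_k/m)|S^m|^{1/k}$. In particular, $|S^{jm}|\ge(1-c_k/m)^kj^k|S^m|$ for all $j\ge1$.
\end{cor}

\subsection{Brunn-Minkowski and the nilpotent hull}

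A subset of $\mb{Z}$, or of a finite group, can behave like a $k$-dimensional set even though its thickness is $1$. In $\mb{Z}$ this is detected by the additive hull of \cite{HK,HKT}. We use the following noncommutative version.

Given group elements $u=(u_1,\dots,u_r)$ and lengths $N=(N_1,\dots,N_r)$, let $P(u;N)$ be the set of values of words in the $u_i^{\pm1}$ in which $u_i$ and $u_i^{-1}$ together occur at most $N_i$ times. Suppose $H$ is a finite normal subgroup of $\GG\le G$, that $u_1,\dots,u_r$ generate $\GG/H$, and that the subgroups $\langle u_i,\dots,u_r\rangle$ form a central series of $\GG/H$. We then call the preimage of $P(u;N)$ in $\GG$ a \emph{coset nilprogression of rank $r$}. Here $\GG$ is virtually nilpotent, as the centraliser of $H$ is nilpotent and has finite index, and $\GG$ has Hirsch length at most $r$.

Let $\nil_n^k(B)$ be a smallest set $PY$ containing $B$, where $|Y|\le n$ and $P$ is a coset nilprogression of rank at most $k$. If there is no such set we put $|\nil_n^k(B)|=\infty$. Thus $|\nil_n^{k-1}(B)|=\infty$ whenever $n<w(B)$.

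\begin{thm}\label{local}
For every $k$ and $t\in(0,1]$ there is $c$ such that if $A,B$ are subsets of any group with $t|B|\le|A|\le t^{-1}|B|$ and $|\nil_n^{k-1}(B)|\ge c|B|$, then $|AB|^{1/k}\ge|A|^{1/k}+(1-c/n)|B|^{1/k}$.
\end{thm}

\subsection{Stability}

As in \cite{HKT}, the inequalities come from a description of the pairs with a small product set. Ours applies all the way up to the Brunn-Minkowski bound of the next dimension.

\begin{thm}\label{stab}
For every integer $k\ge0$ and $t,\delta\in(0,1]$ there is $M$ such that the following holds. Let $A,B$ be subsets of any group with $t|B|\le|A|\le t^{-1}|B|$ and
\[ |AB|^{1/(k+1)}\le(1-\delta)\big(|A|^{1/(k+1)}+|B|^{1/(k+1)}\big). \]
Then $A\sub XP$ and $B\sub PY$, where $|X|,|Y|\le M$ and $P$ is a coset nilprogression of rank at most $k$ with $|P|\le M|B|$.
\end{thm}

In particular, a set with $|A^2|\le K|A|$ is covered by $O_K(1)$ translates of a coset nilprogression of size $O_K(|A|)$ and rank at most $\lfloor\log_2K\rfloor$. Cubes show that this rank is optimal. For torsion-free abelian groups this is the Freiman-Bilu theorem \cite{Bi,GT}. In general groups, Breuillard, Green and Tao \cite[Theorem 2.12]{BGT} obtained rank $6\log_2K$ for $K$-approximate groups. Their qualitative theorem is the main external input to our proofs. The idea of bounding the dimension of an approximate group through a nonabelian Brunn-Minkowski inequality goes back to Hrushovski and Tao (see \cite{TaB,JTZ}).

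\section{Lemmas and tools}

Several proofs start from a sequence of counterexamples. In that setting every object may vary along the sequence unless it is called \emph{fixed}, the symbols $O,o,\Omega$ refer to the sequence, and assertions are meant to hold from some term onwards. We pass to subsequences freely.

\subsection{Coverings}

A \emph{$K$-approximate group} is a finite symmetric set $S\ni1$ such that $S^2$ is covered by $K$ left translates of $S$. It satisfies $|S^m|\le K^{m-1}|S|$. We quote two results. In the second we record only the features of the `normal form' of \cite{BGT} that we use.

\begin{thm}[{\cite[Theorem 4.6]{Ta}}]\label{tao}
For every $K$ there is $C$ such that if $|AB|\le K\min\{|A|,|B|\}$, then $A\sub XS$ and $B\sub SY$ for some $C$-approximate group $S$ with $|S|\le C|B|$ and some sets $X,Y$ of size at most $C$.
\end{thm}

\begin{thm}[{\cite[Theorem 2.10]{BGT}}]\label{bgt}
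For every $K$ there is $C$ such that if $S$ is a $K$-approximate group, then $S^4$ contains a coset nilprogression $P$ of rank $r\le C$, with data $H,u,N$, for which
\[ |S|/C\le|P|\le C|H|\prod_i(2\lfloor N_i\rfloor+1) \]
and the products $u_1^{n_1}\cdots u_r^{n_r}$ with $|n_i|\le N_i/C$ are distinct.
\end{thm}

The progression in Theorem \ref{bgt} may wrap around on itself, in which case its rank is not reflected in its doubling. The next lemma removes the wrapping. It is a variant of the properness theorem of Tessera and Tointon \cite{TT}, and we prove the form that we need. The last step uses Gromov's short bases \cite{Gr}. For the standard facts on lattices in nilpotent Lie groups, see \cite[Chapter II]{Ra}.

A \emph{basis} of a group $\LL$ is a generating sequence $u_1,\dots,u_r$ such that the subgroups $\langle u_i,\dots,u_r\rangle$ form a central series with $r$ infinite cyclic factors. Each element is then uniquely of the form $u_1^{n_1}\cdots u_r^{n_r}$. We write $\bx(u;N)$ for the set of elements with $|n_i|\le N_i$ for all $i$.

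\begin{lem}\label{model}
Consider a sequence of pairs $A,B$ with $|AB|=O(\min\{|A|,|B|\})$. Along a subsequence there are a fixed $r\ge0$, a subgroup $\GG$ with a finite normal subgroup $H$, a group $\LL$ with a basis $u_1,\dots,u_r$, a surjective homomorphism $\pi:\LL\to\GG/H$, and integers $N_i\to\infty$ with $N_1=O(N_i)$, such that the following hold. Here $P$ is the preimage of $\pi(P(u;N))$ in $\GG$.
\begin{enumerate}[(a)]
\item For each fixed $m$, we have $P(u;mN)\sub\bx(u;O(N))$, and $\pi$ is injective on $P(u;mN)$.
\item $A\sub XP$ and $B\sub PY$ with $|X|,|Y|=O(1)$. The sets $xP^2$ with $x\in X$ are pairwise disjoint, and so are the sets $P^2y$ with $y\in Y$.
\item Both $|P|$ and $|H|N_1\cdots N_r$ are $O(|B|)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: a separated covering.} Take $S$ from Theorem \ref{tao} and apply Theorem \ref{bgt}. We may assume that the rank is fixed and that each length is bounded or tends to infinity. Delete the generators of bounded length and round the other lengths down. This leaves a symmetric set $Q\sub S^4$, the preimage of a set $P(x_1,\dots,x_d;K)$ under the quotient by a finite normal subgroup $H_0$ of $\GG:=\langle Q\rangle$. Here $K_i\to\infty$, and $\GG/H_0$ is nilpotent of step at most some fixed $s$. The size and distinctness assertions of Theorem \ref{bgt} give $|Q|=\Omega(|S|)$. Also $|Q^m|=O(|B|)$ for each fixed $m$.

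As $SQ\sub S^5$, a maximal family of disjoint sets $gQ$ with $g\in S$ has $O(1)$ members. So $S$ is covered by $O(1)$ left translates of $Q^2$, and by symmetry by $O(1)$ right translates. Hence $A\sub XQ^2$ and $B\sub Q^2Y$ with $|X|,|Y|=O(1)$. If along a subsequence $x^{-1}x'\in Q^{O(1)}$ for distinct $x,x'\in X$, pass to that subsequence and delete $x'$. Treat $Y$ likewise. After $O(1)$ deletions we have $A\sub XQ^{m_0}$ and $B\sub Q^{m_0}Y$ for a fixed $m_0$, and for each fixed $m$ the sets $xQ^m$ are pairwise disjoint, as are the sets $Q^my$.

\emph{Step 2: a free model.} Let $\mathbf F$ be the simply connected Lie group whose Lie algebra is free nilpotent of step $s$ on $E_1,\dots,E_d$. Fix a left-invariant Riemannian metric, and write $\|g\|$ for the distance from $g$ to the identity. This norm is symmetric and subadditive. There are fixed constants $C$ and $C_R$, with $C_R\to1$ as $R\to0$, such that
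\begin{equation}\label{norm}
\|g^\tau\|\le C_R|\tau|\,\|g\|\quad(\|g\|\le R,\ \tau\in\mb{R}),\qquad
\|[g,h]\|\le C\|g\|\,\|h\|\quad(\|g\|,\|h\|\le1).
\end{equation}
On a quotient of $\mathbf F$ by a closed connected normal subgroup, we define the norm of an element to be the least norm of a lift. Then \eqref{norm} holds in all such quotients with the same constants.

The elements $g_i=\exp(E_i/K_i)$ have norm $O(1/K_i)=o(1)$, so all elements of $P(g;K)$ have norm $O(1)$. The $g_i$ generate a lattice $\LL$ in $\mathbf F$ that is free nilpotent of step $s$. Thus $g_i\mapsto x_i$ defines a surjection $\pi:\LL\to\GG/H_0$.

We claim that every $\gamma\in\LL$ of norm $O(1)$ lies in $P(g;K)^{O(1)}$. Suppose $\gamma$ is in the $j$th term of the lower central series of $\LL$, and write it modulo the next term as a product of powers of basic commutators of weight $j$. Consider such a commutator, with letters $g_{i_1},\dots,g_{i_j}$. Its image in the $j$th lower central factor of $\mathbf F$ is a member of a fixed vector space basis divided by $K_{i_1}\cdots K_{i_j}$. So its exponent in $\gamma$ is $O(K_{i_1}\cdots K_{i_j})$. By mixed radix expansion, this exponent is a sum of $O(1)$ products $n_1\cdots n_j$ with $|n_a|\le K_{i_a}$. Modulo the next term, raising the commutator to the power $n_1\cdots n_j$ is the same as raising its $a$th letter to the power $n_a$ for each $a$. Hence multiplication by an element of $P(g;K)^{O(1)}$ moves $\gamma$ into the next term, and its norm is still $O(1)$. The claim follows after $s$ repetitions. We conclude that
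\begin{equation}\label{bounded}
\text{for each fixed $R$, the preimage in $\GG$ of $\pi(\{\gamma\in\LL:\|\gamma\|\le R\})$ lies in $Q^{O(1)}$.}
\end{equation}

\emph{Step 3: removing short relations.} We maintain a quotient $\mathbf L$ of $\mathbf F$ as above, a lattice $\LL\le\mathbf L$ generated by the images of the $g_i$, a finite normal subgroup $H\supseteq H_0$ of $\GG$, and a surjection $\pi:\LL\to\GG/H$ sending $g_i$ to the image of $x_i$ and satisfying \eqref{bounded}.

Suppose that, along a subsequence, $\ker\pi$ has a non-identity element of norm $O(1)$. Taking commutators with the $g_i$ at most $s$ times, we find such an element $z$ that is central in $\LL$, and so in $\mathbf L$. Let $Z=\{z^\tau:\tau\in\mb{R}\}$. Then $\LL\cap Z$ is cyclic and contains $z$, so $\pi(\LL\cap Z)$ is finite and central. Replace $H$ by the preimage of this group in $\GG$, replace $\mathbf L$ by $\mathbf L/Z$, and replace $\LL$ by the lattice $\LL/(\LL\cap Z)$.

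Property \eqref{bounded} is preserved. Indeed, let $\gamma$ be an element of the old lattice whose image has norm at most $R$. Then $\|\gamma z^\tau\|\le R$ for some $\tau$, so $\gamma z^{\lfloor\tau\rfloor}$ has norm $O(1)$ by \eqref{norm}, and it has the same image as $\gamma$ under the old map $\pi$. Each replacement lowers $\dim\mathbf L$, so the process stops. Then the least norm of a non-identity element of $\ker\pi$ tends to infinity (or there is no such element). Let $r=\dim\mathbf L$.

\emph{Step 4: a short basis.} If $r\ge1$, let $v$ be a non-identity element of $\LL$ of least norm. Then $\|v\|=o(1)$. By \eqref{norm} we have $\|[v,g_i]\|<\|v\|$, so $v$ is central. Also $\|v^\tau\|\le\frac34\|v\|$ for $|\tau|\le\frac12$, so $v$ generates the intersection of $\LL$ with $Z=\{v^\tau:\tau\in\mb{R}\}$. Any non-identity element $\gamma'$ of the lattice $\LL/\langle v\rangle\le\mathbf L/Z$ has a lift $\gamma\in\LL$ with $\|v\|\le\|\gamma\|\le\|\gamma'\|+\frac34\|v\|$. Therefore $\|v\|\le4\|\gamma'\|$ and $\|\gamma\|\le4\|\gamma'\|$.

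Put $u_r=v$, repeat the construction in $\mathbf L/Z$, and lift the resulting elements in this way. We obtain a basis $u_1,\dots,u_r$ of $\LL$. If $\lambda_i$ is the norm of $u_i$ in the quotient where it was chosen, then
\[ \lambda_i=o(1),\qquad\lambda_{i+1}\le4\lambda_i,\qquad\|u_i\|\le4^r\lambda_i. \]
Suppose $\gamma=u_1^{n_1}\cdots u_r^{n_r}$ has norm $O(1)$. In the quotient where $u_1$ was chosen we have $\gamma=u_1^{n_1}$, so \eqref{norm} with $\tau=1/n_1$ gives $|n_1|\lambda_1=O(1)$. Then $u_1^{-n_1}\gamma$ has norm $O(1)$, and continuing we get $|n_i|\lambda_i=O(1)$ for all $i$.

Set $N_i=\lceil C'/\lambda_i\rceil$, with $C'$ fixed and so large that $\bx(u;N)$ contains the image of $P(g;K)^{m_0}$. For fixed $m$, all elements of $P(u;mN)$ have norm $O(1)$. So (a) follows from the previous paragraph and Step 3. By \eqref{bounded} we have $Q^{m_0}\sub P\sub Q^{O(1)}$. This gives (b) and $|P|=O(|B|)$. Finally, $|H|N_1\cdots N_r\le|P|$ by (a).
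\end{proof}

\subsection{Iterated product sets}

For sets of very different sizes, the proof in \cite{HKT} relies on Pl\"unnecke's inequality, which fails in nonabelian groups. We use the averaging argument of Coulhon and Saloff-Coste \cite{CS} instead.

\begin{lem}\label{folner}
Suppose $1\in B$ and $|AB|\le(1+\eta)|A|$, and let $U=B\cup B^{-1}$. Then $|Ag\sm A|\le m\eta|A|$ for all $g\in U^m$. If $m\eta\le1/2$ then $|U^m|\le2|A|$.
\end{lem}

\begin{proof}
The function $g\mapsto|Ag\sm A|$ is symmetric and subadditive. It is at most $\eta|A|$ on $B$, as $A\cup Ab\sub AB$. The second assertion follows from $\sum_g|Ag\cap A|=|A|^2$.
\end{proof}

The next standard observation shows that thickness grows along powers.

\begin{lem}\label{cosets}
Let $U\ni1$ be finite and symmetric. If $U^m$ meets $j\le m$ right cosets of a subgroup $\GG$, then $\GG\cap\langle U\rangle$ has index $j$ in $\langle U\rangle$. In particular, if $\langle U\rangle$ is not thin then $w(U^m)>m$ for all $m$.
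\end{lem}

\begin{proof}
The chain $\GG\sub\GG U\sub\dots\sub\GG U^m$ cannot increase at every step. So $\GG U^i=\GG U^{i+1}$ for some $i<m$, and then $\GG\langle U\rangle=\GG U^m$.
\end{proof}

\subsection{Brunn-Minkowski in boxes}

We need the case $p=\infty$ of the Borell-Brascamp-Lieb inequality.

\begin{thm}[see {\cite[Theorem 10.1]{Ga}}]\label{bbl}
Let $f,g,h:\mb{R}^r\to\mb{R}_{\ge0}$ be integrable with $\int f,\int g>0$. If $h(x+y)\ge\max\{f(x),g(y)\}$ whenever $f(x)g(y)>0$, then $(\int h)^{1/r}\ge(\int f)^{1/r}+(\int g)^{1/r}$.
\end{thm}

Let $r\ge1$, and let $\GG=\GG_1>\dots>\GG_{r+1}=H$ be normal subgroups of $\GG$ such that $H$ is finite and each $\GG_i/\GG_{i+1}$ is infinite cyclic and central in $\GG/\GG_{i+1}$. Say that $B\sub\GG$ has \emph{widths at most} $(m_1,\dots,m_r)\in\mb{N}^r$ if, inside each coset of $\GG_i$, it meets at most $m_i$ cosets of $\GG_{i+1}$. Widths are invariant under translation and subadditive under unions.

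The following lemma carries the compression argument of Green and Tao \cite{GT}, as used in \cite{HKT}, along a central series. (A continuous counterpart is in \cite{TaB}, and functional inequalities in $\mb{Z}^k$ are in \cite{Hi}.) It makes no assumption on $A$. We write $x_+=\max\{x,0\}$.

\begin{lem}\label{boxes}
If $A,B\sub\GG$ and $B$ has widths at most $(m_1,\dots,m_r)$, then
\[ |AB|^{1/r}\ge|A|^{1/r}+(|B|-E)_+^{1/r},\qquad\text{where }E=|H|\,m_1\cdots m_r\sum_i m_i^{-1}. \]
\end{lem}

\begin{proof}
To each finite $T\sub\LL:=\GG/H$ we assign a down-set $D(T)\sub\mb{Z}_{\ge0}^r$ by recursion on $r$. For $r=0$ it is empty or a point, according as $T$ is. For $r\ge1$ let $Z=\GG_r/H\cong\mb{Z}$, and put
\[ T_j=\{x\in\LL/Z:|T\cap x|>j\},\qquad D(T)=\{(v,j):j\ge0,\ v\in D(T_j)\}. \]
Since $Z$ is central and $|I+J|\ge|I|+|J|-1$ for non-empty $I,J\sub\mb{Z}$, we have $T_jT'_{j'}\sub(TT')_{j+j'}$. By induction, $D$ preserves inclusions and cardinalities, each $D(T)$ is a down-set, and
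\[ D(T)+D(T')\sub D(TT'). \]
Also $D(T)\sub\prod_i[0,m_i)$ if $T$ has widths at most $(m_1,\dots,m_r)$.

For integers $s\ge0$ let $A_{(s)}=\{x\in\LL:|A\cap x|>s\}$, and let $f(v)$ be the number of $s$ with $v\in D(A_{(s)})$. Thus $f(v)>s$ if and only if $v\in D(A_{(s)})$. The function $f$ is non-increasing in each coordinate, and $\sum f=|A|$. Define $g$ from $B$ and $h$ from $AB$ in the same way. As $A_{(s)}B_{(s')}\sub(AB)_{(\max\{s,s'\})}$, we have $h(v+v')\ge\max\{f(v),g(v')\}$ whenever $f(v)g(v')>0$.

Let $\mathbf 1=(1,\dots,1)$. The function $g$ is at most $|H|$ and is supported on $\prod_i[0,m_i)$, so $\sum_{v\ge0}g(v+\mathbf 1)\ge|B|-E$. We may assume $|B|>E$, since $|AB|\ge|A|$. For $x,y\in\mb{R}_{\ge0}^r$ we have $\lfloor x+y\rfloor\le\lfloor x\rfloor+\lfloor y\rfloor+\mathbf 1$ in each coordinate. As $h$ is non-increasing, Theorem \ref{bbl} applies to $f(\lfloor x\rfloor)$, $g(\lfloor y\rfloor+\mathbf 1)$ and $h(\lfloor z\rfloor)$, extended by zero outside $\mb{R}^r_{\ge0}$. This gives the lemma.
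\end{proof}

When $A$ and $B$ are cut into pieces, the products of the pieces can overlap in complicated ways. It is enough to control the overlaps when one factor is held fixed.

\begin{lem}\label{pieces}
Let $A=\bigcup_iA_i$ and $B=\bigcup_{j=1}^qB_j$ be partitions into non-empty sets. Suppose that the sets $A_iB_j$ are pairwise disjoint when $j$ is fixed, and also when $i$ is fixed. If $|A_iB_j|^{1/r}\ge|A_i|^{1/r}+(|B_j|-E)_+^{1/r}$ for all $i,j$, then $|AB|^{1/r}\ge|A|^{1/r}+(|B|-qE)_+^{1/r}$.
\end{lem}

\begin{proof}
Put $a_i=|A_i|$ and $b_j=(|B_j|-E)_+$. Let $a,b$ be their maxima and $\alpha,\beta$ their sums. Then $\beta\ge(|B|-qE)_+$, and we may assume $\beta>0$. If $b/a\ge\beta/\alpha$, then using only a largest $B_j$ we get
\[ |AB|\ge\sum_ia_i\big(1+(b/a_i)^{1/r}\big)^r\ge\alpha\big(1+(\beta/\alpha)^{1/r}\big)^r=(\alpha^{1/r}+\beta^{1/r})^r. \]
Otherwise $a/b>\alpha/\beta$, and we argue in the same way with a largest $A_i$, summing over the $j$ with $b_j>0$.
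\end{proof}

We can now show that the shortest length $N_1$ controls both the error in the inequality and the degeneracy of $B$.

\begin{lem}\label{both}
In Lemma \ref{model}, suppose $r\ge1$. Then
\begin{enumerate}[(i)]
\item $|AB|^{1/r}\ge|A|^{1/r}+(1-O(1/N_1))|B|^{1/r}$, and
\item $B$ is covered by $O(N_1)$ right translates of a coset nilprogression of rank $r-1$ and size $O(|B|/N_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widetilde\GG=\{(g,\gamma)\in\GG\times\LL:gH=\pi(\gamma)\}$. This group maps onto $\LL$ with kernel isomorphic to $H$, so Lemma \ref{boxes} applies in it. Let $\widetilde P$ be the preimage of $P(u;N)$. By (a) it has widths $O(N_i)$, and the projection $\widetilde\GG\to\GG$ maps $\widetilde P$ onto $P$ and is injective on $\widetilde P^2$. So two subsets of $P$ lift to $\widetilde P$ with no change in their sizes or in the size of their product. By Lemma \ref{boxes} and (c), all non-empty $A',B'\sub P$ satisfy $|A'B'|^{1/r}\ge|A'|^{1/r}+(|B'|-E)_+^{1/r}$ with $E=O(|B|/N_1)$. By (b) we can apply Lemma \ref{pieces} to the non-empty sets $A\cap xP$ and $B\cap Py$. This proves (i).

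For (ii), fix $C$ with $P(u;N)\sub\bx(u;CN)$, and let $P'$ be the preimage in $\GG$ of
\[ \pi\big(P(u_2,\dots,u_r;CN_2,\dots,CN_r)\big). \]
By (a) and (c) we have $|P'|=O(|H|N_2\cdots N_r)=O(|B|/N_1)$. The set $P$ is covered by $O(N_1)$ left translates of $P'$. Both sets are symmetric, so the same holds for right translates, and $B\sub PY$.
\end{proof}

\section{Proofs}

We treat sets of comparable size first. Note that $(a^{1/r}+b^{1/r})^r$ is strictly increasing in $r$ for $a,b>0$. By compactness, if $t\le a/b\le t^{-1}$ then its value at $r=k+1$ exceeds its value at $r=k$ by a factor $1+\Omega_{k,t}(1)$.

\begin{proof}[Proof of Theorem \ref{stab}]
Suppose there are counterexamples with $M\to\infty$, and apply Lemma \ref{model}. If $r\ge k+1$ then Lemma \ref{both}(i) contradicts the hypothesis. So $r\le k$, and then (b) and (c) give the conclusion for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
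Suppose there are counterexamples with $c\to\infty$. As $|AB|\ge|A|$, we have $n>c$. Also $|AB|^{1/k}\le|A|^{1/k}+|B|^{1/k}$, so Lemma \ref{model} applies. Lemma \ref{both}(i) and the remark above show that $r\le k$. If $r<k$ then $|\nil_n^{k-1}(B)|\le|PY|=O(|B|)$, contrary to the hypothesis. So $r=k$. Now Lemma \ref{both}(ii) and the hypothesis force $n=O(N_1)$. Lemma \ref{both}(i) then gives the required inequality with $O(1)$ in place of $c$, which is a contradiction.
\end{proof}

For large $A$ we will not describe the structure of $A$ at all. Instead we place $B$ inside a set whose subsets satisfy the inequality against every $A$.

\begin{lem}\label{hered}
For every $k$ there is $C$ such that if $V$ is finite and $|V^2|\le\frac32\cdot2^k|V|$, then for every $A$ and every $B\sub V$ we have
\[ |AB|^{1/k}\ge|A|^{1/k}+\big(|B|-C|V|/w(V)\big)_+^{1/k}. \]
\end{lem}

\begin{proof}
Suppose there are counterexamples with $C\to\infty$. Then $w(V)>C$, as $|AB|\ge|A|$. Apply Lemma \ref{model} to the pair $V,V$. By Lemma \ref{both}(i) we have $r\le k$. The group $\GG$ is not thin, since $V\sub\GG Y$ and $w(V)\to\infty$. So $r=k$ and $\GG$ has Hirsch length $k$. Thus $\ker\pi$ is finite, and so it is trivial as $\LL$ is torsion-free. Therefore Lemma \ref{boxes} applies in $\GG$ itself, where $P$ has widths $O(N_i)$.

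Partition $A$ by left cosets of $\GG$ and $B$ by right cosets of $\GG$. There are at most $|Y|$ parts of $B$. When translated into $\GG$, each lies in at most $|Y|$ translates of $P$, and so has widths $O(N_i)$. Lemmas \ref{boxes} and \ref{pieces} give $|AB|^{1/k}\ge|A|^{1/k}+(|B|-O(|V|/N_1))_+^{1/k}$. As $w(V)=O(N_1)$ by Lemma \ref{both}(ii), this is a contradiction.
\end{proof}

To find $V$ we multiply doubling estimates over dyadic scales, as is done for iterated sumsets in \cite{HKT}.

\begin{proof}[Proof of Theorem \ref{main}]
In this proof implied constants depend only on $k$. Suppose first that $|A|\ge|B|$, and let $\ell=(|A|/|B|)^{1/k}$. We may assume that $n\ge2$, that $1\in B$, and that
\[ |AB|\le(1+1/\ell)^k|A|\le(1+2^k/\ell)|A|. \]
Since $|\nil_{n-1}^{k-1}(B)|=\infty$, Theorem \ref{local} lets us assume that $\ell$ is large in terms of $k$.

Let $U=B\cup B^{-1}$, and let $J$ be the largest integer with $2^J\le\ell/2^{k+1}$. Lemma \ref{folner} gives $|U^{2^J}|\le2|A|=O(2^{Jk}|B|)$. In terms of $\rho_i=|U^{2^{i+1}}|/(2^k|U^{2^i}|)$, this says that
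\begin{equation}\label{product}
\frac{|U|}{|B|}\prod_{0\le i<J}\rho_i=O(1).
\end{equation}
The group $\langle U\rangle$ is not thin, as $w(B)\ge2$. So $w(U^{2^i})>2^i$ by Lemma \ref{cosets}, and Theorem \ref{local} gives $\rho_i\ge1-O(2^{-i})$. Trivially $\rho_i\ge2^{-k}$. Hence the product of the $\rho_i$ over any set of indices is $\Omega(1)$.

Together with \eqref{product}, this shows that $|U^{2^i}|=O(2^{ik}|B|)$ for all $i\le J$, and that only $O(1)$ indices $i<J$ have $\rho_i>3/2$. As $J$ is large, some $i=O(1)$ has $\rho_i\le3/2$. The set $V=U^{2^i}$ contains $B$, so $w(V)\ge n$, and $|V|=O(|B|)$. By Lemma \ref{hered},
\begin{equation}\label{larger}
|AB|^{1/k}\ge|A|^{1/k}+(1-O(1/n))|B|^{1/k}\qquad\text{whenever }|A|\ge|B|.
\end{equation}

Now suppose $t|B|\le|A|<|B|$. We may assume $|AB|\le2^k|B|$. Let $m=w(A^{-1})$. Some left coset of a thin subgroup $\GG$ contains at least $|A|/m$ elements of $A$, and $B$ meets at least $n$ right cosets of $\GG$. Therefore
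\begin{equation}\label{count}
n|A|/m\le|AB|\le2^k|B|.
\end{equation}
Applying \eqref{larger} to the pair $B^{-1},A^{-1}$ gives
\begin{equation}\label{mirror}
|AB|^{1/k}\ge|A|^{1/k}+|B|^{1/k}-O(|A|^{1/k}/m).
\end{equation}
By \eqref{count} the last term is $O\big((|B|/|A|)^{1-1/k}n^{-1}|B|^{1/k}\big)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cayley}]
By Lemma \ref{cosets} we have $w(S^m)>m$, so the first assertion is Theorem \ref{main} with $t=1$. For the second, apply it to $A=S^m,S^{2m},\dots,S^{(j-1)m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Suppose there are counterexamples with $n\to\infty$. We may assume $1\in A$. As $k\ge2$, \eqref{larger} shows that $|A|<|B|$. Put $\ell=(|B|/|A|)^{1/k}$ and $m=w(A^{-1})$. Since the inequality fails although $|AB|\ge|B|$, we have
\begin{equation}\label{few}
|B|<n|A|.
\end{equation}
Since it fails although \eqref{mirror} holds, we have $m\ell=O(n^{1/k})$. Also $n\le2^k\ell^km$ by \eqref{count}. Thus $m^{k-1}=O(1)$, so $m=O(1)$ and $\ell\to\infty$. In particular $|AB|\le(1+2^k/\ell)|B|=(1+o(1))|B|$.

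Let $U=A\cup A^{-1}$. If $\langle U\rangle$ were thin then $|AB|\ge n|A|$, and \eqref{few} would give
\[ |AB|^{1/k}\ge|A|^{1/k}+(1-n^{-1/k})(n|A|)^{1/k}\ge|A|^{1/k}+(1-n^{-1/k})|B|^{1/k}. \]
So $\langle U\rangle$ is not thin.

We claim that there is a symmetric set $\Sigma\sub U^{O(1)}$, containing $1$ and generating an \emph{infinite} thin group, with $|A\cap x\Sigma|=\Omega(|A|)$ for some $x$. Choose a thin subgroup $\GG_0$ and $x\in A$ with $|A\cap x\GG_0|\ge|A|/m$. As $x^{-1}A\sub U^2$, we may assume that $\GG_0$ is generated by $U^2\cap\GG_0$. If $\GG_0$ is infinite, we take $\Sigma=U^2\cap\GG_0$.

Suppose instead that $\GG_0$ is finite. By Theorem \ref{stab} there is a fixed $M$ such that every set of doubling at most $\frac32\cdot2^k$ is covered by $M$ right translates of a coset nilprogression. Lemma \ref{folner}, applied to $B^{-1},A^{-1}$, gives $|U^{2^J}|=O(2^{Jk}|A|)$ for some $J\to\infty$. Hence some $U^{2^i}$ with $2^i\ge M$ has doubling at most $\frac32\cdot2^k$. By Lemma \ref{cosets}, $\langle U\rangle$ has a finitely generated finite-by-nilpotent subgroup $\GG$ of index at most $M$. The torsion elements of $\GG$ form a finite normal subgroup $H$. This contains $\GG_0\cap\GG$, which has index at most $M$ in $\GG_0$, so $|A\cap x'H|\ge|A|/(mM)$ for some $x'\in A$. The group $\GG$ is infinite, and by Schreier's lemma it is generated by $\GG\cap U^{2M}$. So we can pick $u\in(\GG\cap U^{2M})\sm H$. The group $H\langle u\rangle$ has Hirsch length $1<k$, and $\Sigma=(U^2\cap H)\cup\{u,u^{-1}\}$ proves the claim.

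As $\langle\Sigma\rangle$ is infinite, it has an element $g_i$ of word length $3i$ for every $i$, and the sets $g_i\Sigma$ are disjoint. Since $|\Sigma|=\Omega(|A|)$, some fixed power $W$ of $\Sigma$ has $|W|\ge4|A|$. By Lemma \ref{folner}, applied as before, $|gB\sm B|=o(|B|)$ uniformly for $g\in W$.

Partition $B$ by right cosets of $\langle\Sigma\rangle$, and call a part \emph{light} if it has at most $2|A|$ elements. There are at least $n$ parts, and by \eqref{few} at least $n/2$ of them are light. A light part $B'$ satisfies
\[ \sum_{g\in W}|gB'\cap B|=\sum_{g\in W}|gB'\cap B'|\le|B'|^2\le|W||B'|/2. \]
So $|gB'\sm B|\ge|B'|/2$ on average over $g\in W$, and hence the light parts have total size $o(|B|)$. Finally, let $A_0=A\cap x\Sigma$. The products of $A_0$ with the different parts are disjoint, so by \eqref{few}
\[ |AB|\ge(1-o(1))|B|+\tfrac n2|A_0|\ge(1+\Omega(1))|B|. \]
This contradicts $|AB|\le(1+o(1))|B|$.
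\end{proof}

\section{Concluding remarks}

Our results settle the dependence on $n$ and $t$, but give no bound in terms of $k$. The constants $c_k$ and $n_0(k)$ come from Theorem \ref{bgt} and from compactness, and we have not made them effective. Their growth is of interest even in the abelian case.

\begin{quest}
Does the inequality of Theorem \ref{exact} hold in $\mb{Z}^k$ for all $n\ge C^k$, with $C$ an absolute constant?
\end{quest}

We have proved Theorem \ref{local} only for sets of comparable size. Lemma \ref{hered} needs $\pi$ to be injective on all of $\LL$, which cannot happen in a finite group. In $\mb{Z}$, an unbalanced inequality is proved in \cite{HKT} by assuming non-degeneracy at every scale up to that of $A$.

\begin{quest}
Let $|A|\ge|B|$ and $1\in B$, and put $U=B\cup B^{-1}$. Does the conclusion of Theorem \ref{local} hold, with $c$ depending only on $k$, if $|\nil_{mn}^{k-1}(U^m)|\ge cm^k|B|$ for all $m\le c(|A|/|B|)^{1/k}$?
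\end{quest}

\end{document}
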